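# Beyond the exponent 2/3 for GL(2) shifted convolution sums and the hyperbolic circle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let each of $\lambda_1,\lambda_2$ be the divisor function, the coefficient sequence of a binary theta series, or the Hecke eigenvalues of a cusp form of any level. For fixed $h\ge1$ we evaluate $\sum_{n\le X}\lambda_1(n)\lambda_2(n+h)$ with error $O(X^{2/3-1/9000+\varepsilon})$. This improves the exponent $2/3$ of Deshouillers and Iwaniec in the binary additive divisor problem. It also gives a power saving over Selberg's bound in the hyperbolic circle problem at CM points.

## 1. Introduction

Let $\tau(n)$ be the divisor function, $r(n)$ the number of representations of $n$ as a sum of two squares, and $\lambda_f(n)$ the normalized Hecke eigenvalues of a cusp form $f$. Fix $h\ge1$. The error term in $\sum_{n\le X}\lambda_1(n)\lambda_2(n+h)$ is expected to be $O(X^{1/2+\varepsilon})$ for all these sequences. The known exponents are as follows.

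* For $\tau(n)\tau(n+h)$, Heath-Brown [HB1] obtained $5/6$, and Deshouillers and Iwaniec [DI] obtained $2/3$ in 1982. Later work, notably Motohashi's [Mo], gave uniformity in $h$ but the same exponent.
* For $\lambda_f(n)\lambda_f(n+h)$ the exponent $2/3$ is due to Good [Go] and Jutila [J2]. For $r(n)r(n+h)$ it is also $2/3$; see [I, Chapter 12] and [Ch].
* For $\lambda_f(n+h)r(n)$, Luo [L] obtained $11/12$ for holomorphic $f$, and Lü, Wu and Zhai [LWZ] obtained $5/6$ in level one. Sun [S] obtained $359/384$ for all newforms. The last two results are uniform in $h\le X$.

The same barrier occurs in the hyperbolic circle problem, where Selberg's error term is $O(X^{2/3})$; see [I, Theorem 12.1]. Smaller exponents are known on average over the centre [PR, B]. Chatzakos and Dimakis [CD] recently obtained $1/2+\varepsilon$ for almost every pair of points, by a method that gives no specific pair and does not apply when the two points coincide. For specific points the best result is the saving of $(\log X)^{1/6}$ by Chatzakos, Cherubini, Lester and Risager [CCLR], for Heegner points of different discriminants.

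We obtain an unconditional power saving in both problems. Call a sequence $\lambda$ *admissible* if it is one of the following:

1. the divisor function $\tau(n)$;
2. $c(n)n^{-(k-1)/2}$, where $\sum_{n\ge0}c(n)e(nz)$ is a holomorphic modular form of integral weight $k\ge1$ on a congruence subgroup, cuspidal if $k\ge2$;
3. the Hecke eigenvalues of a cuspidal Maass newform of weight $0$ or $1$, of any level and nebentypus.

The second type includes $r(n)$. The class is closed under complex conjugation. Throughout,
$$\delta=1/9000 .$$

**Theorem 1.** *Let $\lambda_1,\lambda_2$ be admissible and let $h\ge1$. There is a polynomial $P_h$ of degree at most $2$ such that*
$$\sum_{n\le X}\lambda_1(n)\overline{\lambda_2(n+h)}=XP_h(\log X)+O_{\lambda_1,\lambda_2,h,\varepsilon}\big(X^{2/3-\delta+\varepsilon}\big).$$
*The polynomial is zero if either sequence comes from a cusp form, and constant if neither is $\tau$.*

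Next let $B\subset M_2(\mathbb R)$ be an indefinite quaternion algebra over $\mathbb Q$, for example $M_2(\mathbb Q)$. Let $\Gamma$ be a congruence subgroup of the norm one group of an order $\mathcal O\subset B$, with image $\overline\Gamma$ in $PSL_2(\mathbb R)$. A *CM point* is the fixed point in $\mathbb H$ of $K^\times$, for an imaginary quadratic field $K\subset B$.

**Theorem 2.** *Let $z$ be a CM point, and let $z'=gz$ with $g\in B$, $\det g>0$. Then*
$$\#\{\gamma\in\overline\Gamma:2\cosh\operatorname{dist}(\gamma z,z')\le X\}=\frac{\pi X}{\operatorname{vol}(\Gamma\backslash\mathbb H)}+O_{\Gamma,z,z',\varepsilon}\big(X^{2/3-\delta+\varepsilon}\big).$$

For $SL_2(\mathbb Z)$ this covers any $z,z'$ in the same imaginary quadratic field. The case $z=z'=i$ reads
$$\#\{(a,b,c,d)\in\mathbb Z^4: ad-bc=1,\ a^2+b^2+c^2+d^2\le X\}=6X+O(X^{2/3-\delta+\varepsilon}).$$
We have not optimized $\delta$, and we claim no uniformity in $h$.

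### The method

For a smooth sum over an interval of length $Y$ near $X$, spectral theory gives the error $X/\sqrt Y$, while the trivial bound is $Y$. So one needs cancellation when $Y$ is close to $X^{2/3}$. The circle method and Voronoi summation turn this into the problem of beating the trivial bound for
$$\sum_{d,q\asymp Q}e\Big(\frac{h\bar d}{q}\Big)\mathcal F_1(d,q)\overline{\mathcal F_2(d,q)},\qquad \mathcal F_i(d,q)\approx\frac1{\sqrt Q}\sum_{m\asymp Q}\lambda_i(m)\,e\Big(\frac{-md\pm2\sqrt{mX}}q\Big),$$
where $Q\approx X^{1/3}$.

The new step is to cut the $(d,q)$-plane into very small squares, of side $L$. On such a square the frequencies of $\mathcal F_i$ lie on a curve. Hence $\mathcal F_i$ essentially lies in a space of dimension about $L$, although the square has $L^2$ points. We show that multiplication by $e(h\bar d/q)$, compressed to this space, has small norm for most squares.

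This requires cancellation in products of four Kloosterman fractions, which are sums of length $Q$ and modulus $Q^4$. We obtain it from Heath-Brown's $q$-analogue of van der Corput's method [HB2]. For this we use Jutila's circle method [J1], as in [S], with factorable moduli, as in Munshi's work [Mu].

Section 5 contains this argument. Section 6 proves the spectral estimate for longer intervals in the generality we need.

**Conventions.** We write $e(x)=e^{2\pi ix}$. The sequences, $h$, and a small $\varepsilon>0$ are fixed, and implied constants may depend on them. The parameter $X$ is large. We write $A\preceq B$ for $A\ll X^{C\varepsilon}B$, where $C$ denotes an absolute constant. *Negligible* means $O_A(X^{-A})$ for every $A$. A function $b(\rho)$ is *flat* if $(\rho\partial_\rho)^jb\ll_jX^{C(j+1)\varepsilon}$ for all $j\ge0$, uniformly in any other parameters.

## 2. Preliminaries

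### 2.1. Standard facts

We write $\gamma=\begin{pmatrix}a&*\\ q&d\end{pmatrix}\in SL_2(\mathbb Z)$. Fix $N\ge3$ such that the forms underlying $\lambda_1,\lambda_2$ are automorphic for $\Gamma(N)$. Let $\lambda$ be either sequence and $f$ its form.

**Voronoi summation.** Let $1\le q\le X^{0.499}$, and let $g\ll1$ be smooth and supported in $[X/2,2X]$. Up to a negligible error,
$$\begin{aligned}\sum_n\lambda(n)e\Big(\frac{an}q\Big)g(n)={}&\frac1q\int g(\xi)\,\ell_\gamma\Big(\log\frac\xi{q^2}\Big)d\xi\\&+\frac1q\sum_\pm\sum_{m\ge1}\lambda_\gamma(m)e\Big(-\frac{md}{Nq}\Big)\int g(\xi)\frac{\omega_\pm(v)}{\sqrt v}e(\pm2v)\,d\xi,\end{aligned}\tag{2.1}$$
where $v=\sqrt{m\xi/N}/q$. The ingredients have these properties.

* The $\lambda_\gamma(m)$ are the normalized Fourier coefficients of $f|\gamma$. They depend only on $\gamma\bmod N$.
* The polynomial $\ell_\gamma$ comes from the constant term of $f|\gamma$. It is zero for cusp forms, constant in weight one, and linear for $\tau$. It depends only on $(a,q)\bmod N$ and is unchanged by $a\mapsto a+q$.
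* We have $v^j\omega_\pm^{(j)}(v)\ll_j1$ for $v\ge1$.

See [IK, §4.5], [KMV, Appendix A], [HM, Proposition 2.1] and, for general cusps, [AC]. The proofs use only the relation between $f$ and $f|\gamma$. In (2.1) we have written the $J$- and $Y$-Bessel kernels in terms of Hankel functions. The $K$-Bessel terms are negligible because $v\gg X^{0.001}\sqrt m$.

**Coefficient bounds.** We have
$$\sum_{m\le M}|\lambda_\gamma(m)|^4\ll M^{1+\varepsilon},\qquad\sum_{|n-X|\le Y}|\lambda(n)|^2\ll YX^\varepsilon\quad(X^{3/5}\le Y\le X/2).\tag{2.2}$$
For the first two types these follow from the divisor bound and the theorems of Deligne and Deligne–Serre. For Maass forms, $(f|\gamma)(Nz)$ is a finite combination of dilates of newforms, and the first bound follows from Rankin–Selberg theory for their symmetric square lifts [GJ]. The second follows from the Rankin–Selberg asymptotic, whose error term is $O(X^{3/5+\varepsilon})$.

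**Weil's bound.** If a rational function $\phi$ over $\mathbb F_p$ has bounded degree and a simple pole in $\mathbb F_p$, then $\sum_xe(\phi(x)/p)\ll\sqrt p$, with the poles omitted.

### 2.2. Kloosterman sums

For $\mathfrak g\in SL_2(\mathbb Z/N\mathbb Z)$ and $q\ge1$, let $\mathcal G(\mathfrak g,q)$ be the set of $\gamma\equiv\mathfrak g$ with lower left entry $q$ and $0\le a,d<Nq$. As $\mathfrak g$ varies, each reduced residue $a\bmod q$ occurs $N^2$ times. Put
$$\mathrm{Kl}_{\mathfrak g}(k;q)=\sum_{\gamma\in\mathcal G(\mathfrak g,q)}e\Big(\frac{ha}q+\frac{kd}{Nq}\Big).$$
Then
$$\mathrm{Kl}_{\mathfrak g}(0;q)\ll1.\tag{2.3}$$
Indeed, if the sum is not empty, it runs once over the $a\bmod Nq$ that are coprime to $q$ and lie in a given class modulo $N$. Detect coprimality by Möbius inversion over $l\mid q$. The inner sum is then over a class modulo $[l,N]$, and vanishes unless $q\mid h[l,N]$. This leaves $O(1)$ values of $l$, each with $O(1)$ terms.

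### 2.3. A partition of unity

The following is a variant of the delta symbol of Duke, Friedlander and Iwaniec [DFI].

**Lemma 3.** *There is an even Schwartz function $\Psi$ on $\mathbb R^2$ with $\Psi(\mathbf v)\ll e^{-|\mathbf v|^2}$ and $\Psi(\mathbf v)=1+O_A(|\mathbf v|^A)$ for all $A$, which has the following property. For every lattice of covolume one,*
$$\sum\Psi(\mathbf v)=1,\qquad\sum|\Psi(\mathbf v)|\ll1,$$
*where $\mathbf v$ runs over the primitive vectors modulo sign.*

*Proof.* Let $\psi(\mathbf v)=e^{-\pi|\mathbf v|^2/2}-2e^{-2\pi|\mathbf v|^2}$. This is a radial function minus its Fourier transform. The dual lattice is a rotation of the given one, so by Poisson summation $\psi$ sums to $0$ over the lattice. It therefore sums to $1$ over the nonzero vectors. Take $\Psi(\mathbf v)=\sum_{j\ne0}\psi(j\mathbf v)$. Poisson summation in $j$ gives
$$\Psi(\mathbf v)=1+\frac{\sqrt2}{|\mathbf v|}\sum_{j\neq0}\big(e^{-2\pi j^2/|\mathbf v|^2}-e^{-\pi j^2/(2|\mathbf v|^2)}\big),$$
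which gives the behaviour at $0$. Finally, the lattice has $O(1+\varrho^2)$ primitive vectors of length at most $\varrho$. ∎

## 3. The smoothed sum

Let $X^{0.65}\le Y\le X^{0.99}$, and put
$$T=X/Y,\qquad\Xi=T/\sqrt Y.$$
Let $W$ be real, smooth and supported in $[X-Y,X+Y]$, with $W^{(j)}\ll_jY^{-j}$. Define
$$\mathfrak p(t)=\sum_{q\ge1}\frac1{q^2}\sum_{\substack{a\bmod q\\(a,q)=1}}e\Big(\frac{ha}q\Big)\ell_{1,\gamma}(t-2\log q)\overline{\ell_{2,\gamma}(t-2\log q)} .$$
By (2.3) the series converges to a polynomial. Set
$$\mathcal E(W)=\sum_n\lambda_1(n)\overline{\lambda_2(n+h)}W(n)-\int W(\xi)\mathfrak p(\log\xi)\,d\xi .$$

**Proposition A.** *If $X^{2/3-\delta}\le Y\le X^{2/3+2\delta}$, then $\mathcal E(W)\preceq X^{2/3-\delta}$.*

**Proposition B.** *In the whole range of $Y$, $\mathcal E(W)\preceq X/\sqrt Y+X^{5/8}$.*

### 3.1. The main term

Let $W_1=W$. Let $W_2$ be supported in $[X-2Y,X+2Y]$, equal to $1$ on $h+\operatorname{supp}W$, and satisfy the same derivative bounds. With $S_i(\alpha)=\sum_n\lambda_i(n)W_i(n)e(n\alpha)$, our sum is
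$$\int_0^1S_1(\alpha)\overline{S_2(\alpha)}e(h\alpha)\,d\alpha.$$
We drop the index $i$ when it is irrelevant.

For a reduced fraction $a/q$ with $q\geq1$, write
$$\alpha=\frac aq+\beta,\qquad\rho=\frac{\sqrt Y}q,\qquad w=q\beta\sqrt Y,\qquad\Psi_{a/q}(\alpha)=\Psi\Big(\frac1{\rho\log^2X},\,w\log^2X\Big).$$
Note that $\rho w=\beta Y$. The arguments of $\Psi$ are primitive vectors of a lattice of covolume one. By Lemma 3, $\sum_{a/q\in\mathbb Q}\Psi_{a/q}(\alpha)=1$ up to a negligible error, and we may restrict to
$$q\le\sqrt Y\log^3X,\qquad|w|\le1/\log X.\tag{3.1}$$

Let $S^0$ be the first term on the right of (2.1) for $g(\xi)=W(\xi)e(\beta\xi)$. Thus
$$S^0\ll_A Yq^{-1}\log(qX)(1+|\beta|Y)^{-A}.$$
Define the periodic functions
$$G^\sharp(\alpha)=\sum_{a/q\in\mathbb Q}\Psi_{a/q}(\alpha)S_1^0\overline{S_2^0},\qquad G^\flat=S_1\overline{S_2}-G^\sharp .$$

Unfold $\int_0^1G^\sharp(\alpha)e(h\alpha)d\alpha$ into a sum over $q$ and $a\bmod q$ of integrals over $\beta\in\mathbb R$. For $q\le\sqrt YX^{-2\varepsilon}$ we may replace $\Psi_{a/q}$ by $1$ with negligible error. By (2.3), the larger $q$ contribute $\preceq\sqrt Y$, with or without the factor $\Psi_{a/q}$. Plancherel's formula gives
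$$\int S_1^0\overline{S_2^0}e(h\beta)\,d\beta=\frac1{q^2}\int W(\xi)\,\ell_{1,\gamma}\Big(\log\frac\xi{q^2}\Big)\overline{\ell_{2,\gamma}\Big(\log\frac{\xi+h}{q^2}\Big)}d\xi .$$
Since $\log(\xi+h)=\log\xi+O(1/X)$, we conclude that
$$\mathcal E(W)=\int_0^1G^\flat(\alpha)e(h\alpha)\,d\alpha+O(X^{C\varepsilon}\sqrt Y).\tag{3.2}$$

### 3.2. The dual sums

Put $\mu_m=\sqrt{m/(NT)}$ and $\varphi(s)=2T(\sqrt{1+s/T}-1)$. Substitute $\xi=X+Ys$ in (2.1). Up to a negligible error,
$$S(\alpha)=\sqrt Y\,e(-T\rho w)(E^0+E^*),\tag{3.3}$$
where $E^0$ corresponds to $S^0$, and $E^*$ is evaluated at $x=d/(Nq)$:
$$E^0=\rho\,e(2T\rho w)B_0,\qquad E^*=\sum_\pm\sum_{m\ge1}\lambda_\gamma(m)\Big(\frac\rho{T\mu_m}\Big)^{1/2}B_{m,\pm}\,e\big(-mx+2T\rho(w\pm\mu_m)\big).$$
Here
$$\begin{aligned}B_0&=\int W(X+Ys)\,\ell_\gamma\big(\log(\rho^2(T+s))\big)e(\rho ws)\,ds,\\ B_{m,\pm}&=\int W(X+Ys)\frac{\omega_\pm(T\rho\mu_m\sqrt{1+s/T})}{(1+s/T)^{1/4}}\,e\big(\rho ws\pm\rho\mu_m\varphi(s)\big)\,ds.\end{aligned}$$
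Both integrals are over $|s|\le2$. We regard $x,\rho,w$ as real variables. Up to a negligible error,
$$G^\flat(\alpha)=Y\sum_{a/q}\Psi_{a/q}(\alpha)\,G,\qquad G=E_1^*\overline{E_2^*}+E_1^0\overline{E_2^*}+E_1^*\overline{E_2^0},\tag{3.4}$$
with the sum restricted by (3.1).

Trivially $B_{m,\pm}\ll1$, and $\int|B_{m,\pm}|^2dw\ll1/\rho$ by Plancherel. Moreover,
$$B_{m,\pm}\ll_A(1+\rho|w\pm\mu_m|)^{-A}\qquad\text{if }|w\pm\mu_m|\ge4|w|/T.\tag{3.5}$$
To see this, use $|\varphi'-1|\le1.1/T$, $\varphi^{(j)}\ll_j1/T$ for $j\ge2$, and $\mu_m\le|w|+|w\pm\mu_m|$. The phase then has derivative $\asymp\rho|w\pm\mu_m|$, and its higher derivatives are of at most this order. Repeated integration by parts gives (3.5).

A *standard sum with parameters $(U,w)$* is a function on $\mathbb R/\mathbb Z\times[U/8,8U]$ of the form
$$E(x,\rho)=\sum_\pm\ \sum_{\substack{m\ge1\\|w\pm\mu_m|\le X^{3\varepsilon}/U}}\lambda_\gamma(m)\Big(\frac U{T\mu_m}\Big)^{1/2}b_{m,\pm}(\rho)\,e\big(-mx+2T\rho(w\pm\mu_m)\big)$$
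with flat $b_{m,\pm}$. The operator $T^{-1}\rho\partial_\rho$ preserves this class. If $1\preceq U$ and $|w|\le1$, then $m\preceq T$, so $T^{-1}\partial_x$ preserves it too.

**Lemma 4.** *Let $\log^{-4}X\le U\le\sqrt Y$, $\rho\in[U/8,8U]$ and $|w|\le1/\log X$. After discarding negligible terms, the following hold.*

*(a) If $U\le TX^{2\varepsilon}$, then $E^*$ is a standard sum with parameters $(U,w)$. The term $E^0$ occurs only for $|w|\le X^\varepsilon/U$, and then $(T^{-1}\rho\partial_\rho)^jE^0\preceq U$ for $0\le j\le2$.*

*(b) If $U>TX^{2\varepsilon}$, then $G$ is independent of $x$, and $\int|G|\,dw\preceq1$, $\int|G|^2dw\preceq U/T$.*

*Proof.* (a) The truncation follows from (3.5). In the remaining terms, the phase of $B_{m,\pm}$ is
$$\rho(w\pm\mu_m)s\pm\rho\mu_m(\varphi(s)-s).$$
This is linear in $\rho$ and $\preceq1$, so $B_{m,\pm}$ is flat. The claims about $E^0$ follow from its definition.

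(b) By (3.5) only terms with $|w\pm\mu_m|\le4/(T\log X)$ survive. For these, $m=NTw^2+O(1/\log X)$. So there is at most one such term, with the same index in $E_1^*$ and $E_2^*$. When it exists, $m\le T$ and $|w|\gg T^{-1/2}$, so $E^0$ is negligible. Hence $G$ is independent of $x$. By (2.2), for $j=1,2$,
$$\int|G|^jdw\ll U^{j-1}\sum_{m\le T}\frac{|\lambda_{1,\gamma}(m)\lambda_{2,\gamma}(m)|^j}{(Tm)^{j/2}}\preceq(U/T)^{j-1}.\qquad∎$$

## 4. Mean values

For a standard sum write $\|E\|_4^4=\int_{U/4}^{4U}\int_0^1|E|^4\,dx\,d\rho/\rho$.

**Lemma 5.** *(a) Let $1\preceq U\preceq T$, and let $E_w$ be standard sums with parameters $(U,w)$. Then $\int_{-1}^1\|E_w\|_4^4\,dw\preceq1$. If $|w|\le X^\varepsilon/U$, then $\int_0^1|E_w(x,\rho)|^2dx\preceq1$ for each $\rho$.*

*(b) If $E$ is a standard sum with parameters $(1/R,0)$, where $1\le R\le X$, then $\|E\|_4^4\preceq R^2$.*

*Proof.* We may fix the sign and restrict to $M\le m<2M$. Put $\mu=\sqrt{M/T}$, and let $\mathcal I$ be the set of $m$ that occur.

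Expand the fourth power. The integral over $x$ leaves the quadruples $(m,m+k+l;\,m+k,m+l)$. For these,
$$|\mu_m+\mu_{m+k+l}-\mu_{m+k}-\mu_{m+l}|\asymp|kl|\mu/M^2.$$
Insert a smooth majorant in $\rho$ and integrate by parts. The result is negligible unless $|kl|\preceq M^2/(TU\mu)=T\mu^3/U$. There are $\preceq T\mu^3/U$ such pairs with $kl\ne0$. We use Hölder's inequality for each of them, and Cauchy's inequality for the terms with $kl=0$. This gives
$$\|E\|_4^4\preceq\frac{U^2}{T^2\mu^2}\Big(|\mathcal I|+\frac{T\mu^3}U\Big)\sum_{m\in\mathcal I}|\lambda_\gamma(m)|^4 .$$

In (a) we have $\mu\preceq1$ and $|\mathcal I|\preceq1+T\mu/U$. Each $m$ lies in $\mathcal I$ for a set of $w$ of measure $\preceq1/U$. By (2.2), the integral over $w$ is $\preceq U/T+\mu\preceq1$.

In (b) we have $\mu\preceq R$ and $|\mathcal I|\ll T\mu^2$. The bound is then $\preceq\mu^2/R^2+\mu^3/R\preceq R^2$.

For the second claim of (a), Parseval gives the bound $\sum_{m\preceq T/U^2}|\lambda_\gamma(m)|^2U(Tm)^{-1/2}\preceq1$. ∎

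We pass from integrals to sums as follows. If a trigonometric polynomial $F$ has its frequencies in an interval of length $M_0$, orthogonality gives
$$\sum_{d\bmod Nq}\Big|F\Big(\frac d{Nq}\Big)\Big|^2\ll(q+M_0)\int_0^1|F|^2.\tag{4.1}$$
Also $\sum_{q\in J\cap\mathbb Z}|F(q)|^2\ll\int_J(|F|^2+|FF'|)$ for smooth $F$ on an interval $J$ of length at least $1$. Let $E$ be a standard sum with one sign and with $m$ in an interval of length $M_0$. Put $Q=\sqrt Y/U$ and assume $Q\geq1$. Applying both inequalities to $E^2$ gives
$$\sum_{Q/4\le q\le4Q}\ \sum_{d\bmod Nq}\Big|E\Big(\frac d{Nq},\frac{\sqrt Y}q\Big)\Big|^4\ll(Q+M_0)(Q+T)\big(\|E\|_4^4+\|T^{-1}\rho\partial_\rho E\|_4^4\big).\tag{4.2}$$

**Lemma 6.** *$\|G^\flat\|_{L^2[0,1]}\preceq Y(1+\Xi)$.*

*Proof.* By (3.4), Lemma 3 and Cauchy's inequality, $|G^\flat|^2\ll Y^2\sum_{a/q}|\Psi_{a/q}||G|^2$ up to a negligible error. We have $d\alpha=dw/(q\sqrt Y)$. So it suffices to show, for fixed $\gamma\bmod N$ and $1\le Q\le\sqrt Y\log^3X$, that
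$$\int_{|w|\le1/\log X}\ \sum_{Q\le q<2Q}\ \sum_{d\bmod Nq}|G|^2\,dw\preceq Q\sqrt Y(1+\Xi)^2.$$
Put $U=\sqrt Y/Q$. In case (b) of Lemma 4 the left side is $\preceq Q^2U/T\le Q\sqrt Y$.

In case (a) we have $M_0\preceq T/U=Q\Xi$ and $Q+T\preceq\sqrt Y(1+\Xi)$. The term $E_1^*\overline{E_2^*}$ is therefore acceptable by (4.2) and Lemma 5(a). By (4.1) and Lemma 5(a), the other two terms contribute
$$\preceq U^{-1}\cdot U^2\cdot Q^2(1+\Xi)=Q\sqrt Y(1+\Xi).\qquad∎$$

## 5. Short intervals: proof of Proposition A

### 5.1. The moduli

Write $Y=X^{2/3+\vartheta\delta}$ with $-1\le\vartheta\le2$, so that $\Xi=X^{-3\vartheta\delta/2}$. Put
$$R=X^{(1+\vartheta)\delta}\max(1,\Xi),\qquad Q=R\sqrt Y,\qquad P=Q^{1/5},\qquad L=\lfloor P^{1/25}\rfloor .$$
Then
$$X^\delta\le R\le X^{3\delta},\qquad1\le R\Xi\le X^{3\delta},\qquad T\le Q,\qquad X^{1/3}\le Q\le X^{1/3+4\delta}.\tag{5.1}$$

Let $\mathcal Q$ be the set of products $q=pc$ of primes $p\equiv c\equiv1\pmod N$ with
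$$P<p\le\sqrt2P,\qquad P^4<c\le\sqrt2P^4.$$
The number $\Phi$ of reduced fractions modulo $1$ with denominator in $\mathcal Q$ is $\gg Q^2/\log^2Q$. Let
$$\tilde I(\alpha)=\frac Y{2\Phi}\sum_{q\in\mathcal Q}\ \sum_{(a,q)=1}\mathbf 1_{|\alpha-a/q|\le1/Y}.$$
Jutila's lemma ([J1]; see also [Mu, Lemma 4]) holds for any $\mathcal Q\subset[1,2Q]$ when $2Q\le Y\le4Q^2$. It states that
$$\int_0^1|1-\tilde I|^2\ll YQ^{2+\varepsilon}/\Phi^2,$$
which here is $\preceq R^{-2}$. By Lemma 6,
$$\int_0^1(1-\tilde I)G^\flat e(h\alpha)\,d\alpha\preceq\frac{Y(1+\Xi)}R\ll X^{2/3-\delta}.\tag{5.2}$$
It remains to estimate the integrals of $\tilde IS_1\overline{S_2}e(h\alpha)$ and $\tilde IG^\sharp e(h\alpha)$.

### 5.2. Correlations of Kloosterman fractions

Define $K$ on $\mathbb Z^2$ by
$$K(d,q)=e\big(h\,\overline{Nd}/q\big)\quad\text{if }q\in\mathcal Q,\ 0\le d<q,\ (d,q)=1,$$
and $K=0$ otherwise. Let $\mathcal B=[1,L]^2\cap\mathbb Z^2$.

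**Lemma 7.** *Let $\mathbf j_1,\dots,\mathbf j_4\in\mathcal B$, and suppose that one of them differs from all the others. Let $q\in\mathbb Z$, and let $I$ be an interval of length at most $D$, where $P^4\le D\le Q$. Then*
$$\sum_{\mathbf n=(d,q),\ d\in I}K(\mathbf n+\mathbf j_1)\overline{K(\mathbf n+\mathbf j_2)}K(\mathbf n+\mathbf j_3)\overline{K(\mathbf n+\mathbf j_4)}\preceq D\Big(\frac{P^4}D\Big)^{1/8}.$$

*Proof.* Write $\mathbf j_i=(j_i,l_i)$. We may assume that each $q_i=q+l_i$ lies in $\mathcal Q$. Distinct $q_i$ are coprime, since they differ by less than $P$. The conditions $0\le d+j_i<q_i$ only shorten $I$.

By the Chinese remainder theorem, the summand is a product over the primes $\varpi\mid q_1q_2q_3q_4$ of factors
$$e\big(\phi_\varpi(d)/\varpi\big),\qquad\phi_\varpi(d)=u_\varpi\sum_{i:\ \varpi\mid q_i}\frac{(-1)^{i}}{d+j_i},\qquad u_\varpi\in\mathbb F_\varpi^\times .$$
Such a factor is read as $0$ when one of its denominators vanishes.

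Let $\mathbf j_{i_0}$ be the isolated point, and let $c$ be the large prime factor of $q_{i_0}$. Then $\phi_c\ne0$, because it has a pole at $-j_{i_0}$. Let $c_1,c_2,c_3$ be the other large primes, with $c_i=1$ for any that are missing. We remove these three primes by differencing.

Put $H=\lfloor D/P^4\rfloor\le P$. Suppose that $|A|,|g|\le1$, that $A$ has period $c_i$, and that $g$ is supported on an interval of length at most $D$. Then
$$\sum_dA(d)g(d)=\frac1H\sum_dA(d)\sum_{k=1}^Hg(d+kc_i),$$
so Cauchy's inequality gives
$$\Big|\frac1D\sum_dA(d)g(d)\Big|^2\ll\frac1H+\max_{1\le k<H}\Big|\frac1D\sum_dg(d+kc_i)\overline{g(d)}\Big|.$$
Apply this for $i=1,2,3$ in turn. If $\Sigma$ is the sum in the lemma, we obtain
$$|\Sigma/D|^8\ll1/H+\max|\Sigma'|/D.$$
Here $\Sigma'$ is a sum, over an interval of length at most $D$, of a product of factors $e(\tilde\phi_\varpi(d)/\varpi)$, each set to zero at $O(1)$ residues. The prime $\varpi$ runs over $c$ and the small primes. The function $\tilde\phi_\varpi$ is the third difference of $\phi_\varpi$ with steps $k_1c_1,k_2c_2,k_3c_3$. These steps are nonzero modulo $\varpi$.

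If $\phi_\varpi\ne0$, it vanishes at infinity to an order between $1$ and $4$. Since $\varpi$ is large, each difference raises this order by exactly one. Thus $\tilde\phi_\varpi$ is nonzero and vanishes at infinity, so it has a pole. Its poles are simple and lie in $\mathbb F_\varpi$. By Weil's bound, the complete sum modulo $\varpi$, with any additive twist, is $O(\sqrt\varpi)$.

This applies to $c$, and to the small prime of any modulus that occurs only once among the $q_i$. For the small prime of a repeated modulus we use the trivial bound $O(P)$. Every twisted complete sum is therefore $O(P^2\sqrt c)=O(P^4)$. The modulus is at least $Q\ge D$, so completion gives $\Sigma'\ll P^4\log Q$. The lemma follows. ∎

### 5.3. The main estimate

Fix $|u|\le1$, and let $\alpha=a/q+u/Y$ with $q\in\mathcal Q$. Represent $a\bmod q$ by a multiple of $N$. Choose $\gamma$ with bottom row $(q,Nd)$, where $0\le d<q$. Then
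$$e(ha/q)=K(d,q),\qquad\gamma\equiv\begin{pmatrix}0&-1\\1&0\end{pmatrix}\pmod N.$$
In particular $\lambda_\gamma$ and $\ell_\gamma$ do not depend on $a$ or $q$.

Now use (3.3) with $\rho w=u$ held fixed and $\rho\asymp1/R$. By (3.5) we may truncate at $\mu_m\le X^{3\varepsilon}R$. The remaining $B_{m,\pm}$ and $B_0$ are flat in $\rho$. Hence, up to a negligible error,
$$S(\alpha)=\sqrt Ye(Tu)\mathcal F(d,q),\qquad\mathcal F(d,q)=\rho B_0+E(d/q,\rho),$$
where $E$ is a standard sum with parameters $(1/R,0)$. We can write
$$\mathcal F(d,q)=\sum_\pm\sum_{0\le m\le M}a_mb_{m,\pm}(q)\,e\big(\theta_{m,\pm}(d,q)\big),\qquad\theta_{m,\pm}(d,q)=\frac{-md\pm2\sqrt{mX/N}}q .$$
Here $M=NTR^2X^{6\varepsilon}$, the $b_{m,\pm}$ are flat, and $\sum|a_m|\preceq R\sqrt T$ by (2.2). Put
$$\Lambda=M/Q,\qquad\text{so that}\quad1\le\Lambda\preceq R\Xi .$$
By (4.2), Lemma 5(b) and $T\le Q$,
$$\sum_{Q/4\le q\le4Q}\ \sum_{|d|\le4Q}|\mathcal F(d,q)|^4\preceq Q^2\Lambda R^2.\tag{5.3}$$
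We also have $\sqrt{MX}\le MQ$. So in the region of (5.3), the first derivatives of $\theta_{m,\pm}$ are $O(\Lambda)$ and the second derivatives are $O(\Lambda/Q)$.

**Proposition 8.** *We have*
$$\Sigma_0:=\sum_{\mathbf n\in\mathbb Z^2}K(\mathbf n)\mathcal F_1(\mathbf n)\overline{\mathcal F_2(\mathbf n)}\preceq Q^{2-1/500}R\,\Lambda^{5/4}.$$

*Proof.* **Step 1: localization.** Fix a real Schwartz function $\eta$ on $\mathbb R^2$ with $\eta\ge1$ on $[0,1]^2$ and with $\hat\eta$ supported in the unit disc. Let $\mathcal R$ be the set of integer points with $|d|\le2Q$ and $Q/2\le q\le2Q$. By translation,
$$\Sigma_0\sum_{\mathbf j\in\mathcal B}\eta(\mathbf j/L)^2=\sum_{\mathbf n\in\mathcal R}\sum_{\mathbf j\in\mathcal B}K(\mathbf n+\mathbf j)\,\eta(\mathbf j/L)^2\mathcal F_1(\mathbf n+\mathbf j)\overline{\mathcal F_2(\mathbf n+\mathbf j)}.$$
For $\mathbf n=(d,q)\in\mathcal R$, define $F_{\mathbf n}\in\ell^2(\mathbb Z^2)$ by linearizing the phases:
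$$F_{\mathbf n}(\mathbf j)=\eta(\mathbf j/L)\sum_{\pm,m}a_mb_{m,\pm}(q)\,e\big(\theta_{m,\pm}(\mathbf n)+\mathbf j\cdot\nabla\theta_{m,\pm}(\mathbf n)\big).$$
For $|\mathbf j|\le LX^\varepsilon$, Taylor's formula and (5.1) give
$$F_{\mathbf n}(\mathbf j)-\eta(\mathbf j/L)\mathcal F(\mathbf n+\mathbf j)\preceq R\sqrt T\,L^2\Lambda/Q\ll Q^{-1/3}.$$
The larger $\mathbf j$ contribute negligibly to $\|F_{\mathbf n}\|$. Hence (5.3) and Cauchy's inequality give
$$\sum_{\mathbf n\in\mathcal R}\|F_{\mathbf n}\|^4\preceq L^4Q^2\Lambda R^2.\tag{5.4}$$
Let $K_{\mathbf n}$ be the operator on $\ell^2(\mathbb Z^2)$ of multiplication by $\mathbf 1_{\mathcal B}(\mathbf j)K(\mathbf n+\mathbf j)$. Using (5.3) again for the error term, we get
$$|\Sigma_0|\ll L^{-2}\sum_{\mathbf n\in\mathcal R}|\langle K_{\mathbf n}F_{1,\mathbf n},F_{2,\mathbf n}\rangle|+Q^{7/4}.\tag{5.5}$$

**Step 2: the frequencies lie near a curve.** Partition $\mathcal R$ into $O(Q^2/D)$ segments $\mathcal S=I\times\{q\}$, each of length at most
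$$D=Q/(\Lambda L).$$
Note that $P^4\le D\le Q$. Fix a segment $\mathcal S$ and a point $(d_0,q)$ on it. As $m$ runs through the real interval $[0,M]$, the points
$$\nabla\theta_{m,\pm}(d_0,q)=\Big(-\frac mq,\ \frac{md_0\mp2\sqrt{mX/N}}{q^2}\Big)$$
trace a curve of length $O(\Lambda)$. Moving $d_0$ within $I$ moves them by $O(MD/Q^2)=O(1/L)$.

It follows that the Fourier transforms of all the $F_{i,\mathbf n}$ with $\mathbf n\in\mathcal S$ are supported in one set $\Omega\subset\mathbb R^2/\mathbb Z^2$. This set is the image of an $O(1/L)$-neighbourhood of the curve, so
$$|\Omega|\ll\Lambda/L.$$
Let $\Pi$ be the orthogonal projection of $\ell^2(\mathbb Z^2)$ onto the functions with Fourier support in $\Omega$. It is convolution with $\kappa(\mathbf j)=\int_\Omega e(\mathbf j\cdot\xi)\,d\xi$, and
$$|\kappa(\mathbf j)|\le|\Omega|,\qquad\sum_{\mathbf j,\mathbf j'\in\mathcal B}|\kappa(\mathbf j-\mathbf j')|^2\le L^2|\Omega|.\tag{5.6}$$
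With $A_{\mathbf n}=\Pi K_{\mathbf n}\Pi$, we have
$$|\langle K_{\mathbf n}F_{1,\mathbf n},F_{2,\mathbf n}\rangle|\le\|A_{\mathbf n}\|\,\|F_{1,\mathbf n}\|\,\|F_{2,\mathbf n}\|.\tag{5.7}$$

**Step 3: the fourth moment of the norm.** The operator $A_{\mathbf n}$ has finite rank, and
$$\begin{aligned}\|A_{\mathbf n}\|^4&\le\operatorname{tr}\big((A_{\mathbf n}A_{\mathbf n}^*)^2\big)\\&=\sum_{\mathbf j_1,\dots,\mathbf j_4\in\mathcal B}K(\mathbf n+\mathbf j_1)\overline{K(\mathbf n+\mathbf j_2)}K(\mathbf n+\mathbf j_3)\overline{K(\mathbf n+\mathbf j_4)}\prod_{i\bmod4}\kappa(\mathbf j_i-\mathbf j_{i+1}).\end{aligned}$$
Sum this over $\mathbf n\in\mathcal S$. The kernel $\kappa$ is the same for all these $\mathbf n$.

If no $\mathbf j_i$ is isolated, the four points coincide in pairs. By (5.6), such terms contribute $O(DL^2|\Omega|^3)$.

For the other terms we use Lemma 7, together with
$$\sum_{\mathbf j_1,\dots,\mathbf j_4\in\mathcal B}\ \prod_i|\kappa(\mathbf j_i-\mathbf j_{i+1})|\le(L^2|\Omega|)^2 .$$
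This inequality follows from (5.6) and Cauchy's inequality, on separating the factors with $i$ even from those with $i$ odd. Altogether,
$$\frac1D\sum_{\mathbf n\in\mathcal S}\|A_{\mathbf n}\|^4\preceq\frac{\Lambda^3}L+(\Lambda L)^2\Big(\frac{\Lambda L}P\Big)^{1/8}\ll\Lambda^3P^{-1/25}.$$
Hence $\sum_{\mathbf n\in\mathcal R}\|A_{\mathbf n}\|^4\preceq Q^2\Lambda^3P^{-1/25}$. By (5.4), (5.5), (5.7) and Hölder's inequality,
$$\Sigma_0\preceq L^{-2}(Q^2)^{1/4}(Q^2\Lambda^3P^{-1/25})^{1/4}(L^4Q^2\Lambda R^2)^{1/2}=Q^2R\Lambda^{5/4}P^{-1/100}.\qquad∎$$

Integrating over $u$, we obtain
$$\int_0^1\tilde IS_1\overline{S_2}\,e(h\alpha)\,d\alpha\preceq YR(R\Xi)^{5/4}Q^{-1/500}.$$
Now $YR(R\Xi)^{5/4}=X^{2/3+\nu\delta}$, where $\nu=\frac94+\frac{11}8\vartheta$ for $0\le\vartheta\le2$, and $\nu=\frac94-2\vartheta$ for $-1\le\vartheta\le0$. So $\nu\le5$. Also $Q^{-1/500}\le X^{-1/1500}=X^{-6\delta}$. Therefore
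$$\int_0^1\tilde IS_1\overline{S_2}\,e(h\alpha)\,d\alpha\preceq X^{2/3-\delta}.\tag{5.8}$$

### 5.4. The term $G^\sharp$

This term vanishes if either form is cuspidal. In general, fix $q\in\mathcal Q$ and $|u|\le1$, and consider
$$\Sigma^\sharp=\sum_ae(ha/q)\,G^\sharp(a/q+u/Y),$$
where $a$ runs over the reduced residues modulo $q$, represented by multiples of $N$.

For a fraction $a'/q'$ in the definition of $G^\sharp$, put $t=aq'-a'q$. By (3.1) we may assume $q'\le\sqrt Y\log^3X<q$ and $|t|\ll R\log^3X$. Then $0<|t|<P$, so $(t,q)=1$. The triples $(a,a',q')$ therefore correspond bijectively to the pairs $(t,q')$ with $(q',tq)=1$. Under this correspondence,
$$a\equiv t\overline{q'}\pmod q,\qquad a'\equiv-t\pmod N.$$

Fix $t$ and the class of $q'$ modulo $Nt$. This fixes the polynomials $\ell_{i,\gamma'}$. The summand is $e(ht\overline{q'}/q)\Theta(q')$, where
$$\Theta=\Psi_{a'/q'}\cdot(Y/q')^2B_{0,1}\overline{B_{0,2}},$$
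and the integrals $B_{0,i}$ are evaluated at $\rho w=u+tY/(qq')$. They are negligible unless $|t|Y/(qq')\le X^\varepsilon$. In that range $\sqrt Y/R\preceq q'$, and $\Theta/(YR^2)$ is a flat function of $q'$.

By Weil's bound, completion and partial summation, the sum over this progression is $\preceq YR^2Q^{1/2}$. There are $\preceq R^2$ choices of $t$ and the progression, so $\Sigma^\sharp\preceq YR^4Q^{1/2}$. Hence
$$\int_0^1\tilde IG^\sharp e(h\alpha)\,d\alpha\preceq YR^4Q^{-1/2}\ll X^{0.51}.$$
Together with (3.2), (5.2) and (5.8), this proves Proposition A. ∎

## 6. Long intervals: proof of Proposition B

We need the following estimate for sums of Kloosterman sums. Its proof is a mean square version of the argument of Goldfeld and Sarnak [GS].

**Lemma 9.** *Let $Q,T\ge1$. Let $F(x,q)$ be smooth on $\mathbb R/\mathbb Z\times(0,\infty)$ and supported in $Q/2\le q\le2Q$. Put*
$$\|F\|_{(T)}=\sum_{0\le i,j\le2}T^{-i-j}\|\partial_x^i(q\partial_q)^jF\|_{L^2(dx\,dq/q)}.$$
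*Then*
$$\sum_q\sum_{\gamma\in\mathcal G(\mathfrak g,q)}e\Big(\frac{ha}q\Big)F\Big(\frac d{Nq},q\Big)\ll\big(Q^{1+2\varepsilon}T+Q^{5/4}T^{5/8}\big)\|F\|_{(T)}.$$

*Proof.* Write $s=\sigma+it$. For $\kappa\in\{0,1\}$ put
$$Z(k,s)=\sum_{q\ge1}\big(\mathrm{Kl}_{\mathfrak g}(k;q)+(-1)^\kappa\mathrm{Kl}_{-\mathfrak g}(k;q)\big)q^{-2s}.$$
It suffices to treat these two combinations of $\mathfrak g$ and $-\mathfrak g$. Let
$$\mathcal D=\{\tfrac12+\varepsilon\le\sigma\le2\}\setminus\{\sigma<\tfrac58,\ |t|<1\}.$$

**Step 1: Poincaré series.** Let $\Gamma_\infty$ be generated by $z\mapsto z+N$. For $\sigma>1$ put
$$\mathcal P(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\{\gamma\equiv\mathfrak g\}}(\operatorname{Im}\gamma z)^s\,e(h\gamma z)\Big(\frac{|qz+d|}{qz+d}\Big)^\kappa .$$
This has weight $\kappa$ for $\Gamma(N)$. For $\kappa=0$ it is orthogonal to the constants. With $\Delta_\kappa=-y^2(\partial_x^2+\partial_y^2)+i\kappa y\partial_x$, we have
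$$(\Delta_\kappa-s(1-s))\mathcal P(\cdot,s)=4\pi h(s-\kappa/2)\mathcal P(\cdot,s+1),$$
and $\mathcal P(z,s+1)\ll1$ for $\frac12\le\sigma\le2$.

The spectrum of $\Delta_1$ lies in $[\frac14,\infty)$. By Kim and Sarnak [K], the nonzero spectrum of $\Delta_0$ lies in $[\frac14-(\frac7{64})^2,\infty)$. For $s\in\mathcal D$, the distance from $s(1-s)$ to these sets is $\gg|s|$. So $\mathcal P(\cdot,s)$ continues holomorphically to $\mathcal D$ with bounded $L^2$ norm.

For $y_0\le1$, the region $0\le x\le N$, $y\ge y_0$ contains $O(1/y_0)$ points of any orbit [I, Lemma 2.10]. Hence
$$\int_{y_0}^{2y_0}\int_0^N|\mathcal P(z,s)|^2\,dx\,\frac{dy}y\ll1\qquad(s\in\mathcal D).\tag{6.1}$$

**Step 2: Fourier expansion.** In the terms with $q\ne0$, replace $e(h\gamma z)$ by $e(ha/q)$. Poisson summation gives, for $\sigma>1$,
$$\mathcal P(z,s)=\frac{y^{1-s}}N\sum_{k\in\mathbb Z}Z(k,s)\,V_s\Big(\frac{2\pi ky}N\Big)e\Big(\frac{kx}N\Big)+\mathcal H(z,s),\tag{6.2}$$
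where
$$V_s(\xi)=\int_{\mathbb R}(1+x^2)^{-s}\Big(\frac{|x+i|}{x+i}\Big)^\kappa e^{-i\xi x}dx .$$
Since $|\gamma z-a/q|=1/|q(qz+d)|$, the remainder $\mathcal H$ is holomorphic for $\sigma>0$ and satisfies
$$\mathcal H(z,s)\ll y^\sigma+\sum_{q\ge1}\sum_{d\in\mathbb Z}\frac{y^\sigma}{|qz+d|^{2\sigma}}\min\Big(1,\frac1{q|qz+d|}\Big).$$

For $b>1$, the norm of $\sum_d|qz+d|^{-b}$ in $L^2(dx)$ is $\ll_b(qy)^{1/2-b}+(qy)^{1-b}$. Use the first term of the minimum for $q\le y^{-1/2}$ and the second for larger $q$. For $y\le1$ and $\frac12+\varepsilon\le\sigma\le\frac58$, this gives
$$\|\mathcal H(\cdot+iy,s)\|_{L^2[0,N]}\ll y^{-1/4}.\tag{6.3}$$
For $\frac58\le\sigma\le2$ it gives a fixed power of $1/y$.

**Step 3: a lower bound for $V_s$.** We claim that there is $c_0=c_0(\varepsilon)>0$ such that
$$|V_s(\xi)|\gg|s|^{-1/2}\qquad(s\in\mathcal D,\ |\xi|\le c_0|s|).\tag{6.4}$$
For bounded $t$ this follows by continuity from
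$$|V_s(0)|=\sqrt\pi\,\big|\Gamma(s+\tfrac{\kappa-1}2)/\Gamma(s+\tfrac\kappa2)\big|\ne0.$$

For large $|t|$, split the integral smoothly into a piece with $|x|\le\frac12$ and pieces with $|x|\asymp2^j$, $j\ge0$. The phase is $-t\log(1+x^2)-\xi x$.

* The first piece has one nondegenerate stationary point, close to $0$. By stationary phase its modulus is at least $|t|^{-1/2}$.
* Unless $2^j\asymp|t/\xi|$, one integration by parts bounds the $j$-th piece by $O(2^{j(1-2\sigma)}/|t|)$. These pieces total $O_\varepsilon(1/|t|)$.
* The second derivative test bounds the $O(1)$ remaining pieces by $O(2^{j(1-2\sigma)}|t|^{-1/2})=O(c_0^{2\varepsilon}|t|^{-1/2})$.

This proves (6.4) when $c_0$ is small enough.

**Step 4: conclusion.** Take Fourier coefficients in (6.2) with $y$ small. By (6.4), $Z(k,s)$ continues holomorphically to $\mathcal D$, and the identity between Fourier coefficients persists there.

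For $J\ge|s|$, take $y_0$ to be a small constant times $|s|/J$. Bessel's inequality, (6.1), (6.3) and (6.4) give
$$\sum_{|k|\le J}|Z(k,s)|^2\ll|s|\,(J/|s|)^{5/2-2\sigma}\qquad(s\in\mathcal D,\ \sigma\le\tfrac58).\tag{6.5}$$
In the rest of $\mathcal D$, the same argument gives a bound polynomial in $J$ and $|s|$.

Write $F(x,q)=\sum_kF_k(q)e(kx)$ and $\tilde F_k(s)=\int F_k(q)q^{2s}\,dq/q$. By Mellin inversion, the sum to be estimated is
$$\frac1{\pi i}\int\sum_k\tilde F_k(s)Z(k,s)\,ds.$$
Move the contour to the left boundary of $\mathcal D$.

On the half-lines $\sigma=\frac12+\varepsilon$, $|t|\ge1$, the bound (6.5) gives
$$\int\sum_k\frac{|Z(k,s)|^2\,dt}{(1+|k|/T)^2(1+|t|/T)^4}\ll\int\frac{|t|+T^{3/2}|t|^{-1/2}}{(1+|t|/T)^4}\,dt\ll T^2 .$$
By Cauchy's inequality and Plancherel, these half-lines contribute $O(Q^{1+2\varepsilon}T\|F\|_{(T)})$.

On the bounded part of the contour, (6.5) and Cauchy's inequality bound the integrand by $Q^{2\sigma}T^{5/4-\sigma}\|F\|_{(T)}$. This is largest at $\sigma=\frac12+\varepsilon$ or $\sigma=\frac58$, and both values are acceptable. ∎

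*Proof of Proposition B.* By (3.4), up to a negligible error the integral in (3.2) equals
$$\frac{\sqrt Y}{N^2}\sum_{\mathfrak g}\int\sum_q\frac1q\,\Psi\Big(\frac1{\rho\log^2X},w\log^2X\Big)e\Big(\frac{hw}{q\sqrt Y}\Big)\sum_{\gamma\in\mathcal G(\mathfrak g,q)}e\Big(\frac{ha}q\Big)G\ dw .$$
Use a smooth dyadic partition into ranges $Q/2\le q\le2Q$, with $1\le Q\ll\sqrt Y\log^3X$. Restrict to $|w|\le1/\log X$, and put $U=\sqrt Y/Q$.

In case (b) of Lemma 4, $G$ is independent of $x$. By (2.3) the piece is $\preceq\sqrt Y$.

In case (a), let $F_w$ be the product of $G$ with the dyadic cutoff, $Q/q$, $\Psi$ and $e(hw/(q\sqrt Y))$. These four factors are flat. Standard sums are preserved by $T^{-1}\partial_x$ and $T^{-1}\rho\partial_\rho$. So Lemmas 4(a) and 5(a) give
$$\int\|F_w\|_{(T)}\,dw\preceq1+U\cdot U^{-1}\ll1,$$
where the second term accounts for the products involving $E^0$. By Lemma 9 the piece is
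$$\preceq\sqrt Y\big(T+Q^{1/4}T^{5/8}\big)\preceq X/\sqrt Y+X^{5/8}.$$
Summing over $Q$ and using (3.2) proves Proposition B. ∎

## 7. Proofs of the theorems

*Proof of Theorem 1.* It suffices to show that
$$\sum_{x<n\le2x}\lambda_1(n)\overline{\lambda_2(n+h)}=\int_x^{2x}\mathfrak p(\log\xi)\,d\xi+O(x^{2/3-\delta+C\varepsilon}).$$
Write $\mathbf 1_{(x,2x]}$ as a sum of weights $W$ as in Section 3, with centres $X\asymp x$, and a bounded remainder supported within $O(x^{2/3-\delta})$ of the endpoints. We use $O(x^{0.01})$ weights with $Y\asymp x^{0.99}$, and $O(1)$ weights for each smaller dyadic $Y\ge(2x)^{2/3-\delta}$.

The remainder contributes $\preceq x^{2/3-\delta}$, by (2.2) and Cauchy's inequality. The longest weights contribute $\preceq x^{0.01+5/8}$ in total, by Proposition B. Each other weight contributes $\preceq x^{2/3-\delta}$, by Proposition B if $Y\ge X^{2/3+2\delta}$ and by Proposition A otherwise.

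The statements about $P_h$ follow from those about $\ell_\gamma$ in §2.1. ∎

*Proof of Theorem 2.* Let $K\subset B$ be the field fixing $z$. Write $B=K\oplus Kj$, where $jx=\bar xj$ for $x\in K$ and $j^2=b$ is a positive integer. Then
$$\det(x+yj)=|x|^2-b|y|^2.$$
After conjugating $z$ to $i$, the space $K\otimes\mathbb R$ consists of the multiples of rotations, and $Kj\otimes\mathbb R$ consists of the symmetric matrices of trace zero. A real matrix $A$ of positive determinant satisfies $2\cosh\operatorname{dist}(Ai,i)=\operatorname{tr}(AA^t)/\det A$. Hence
$$2\cosh\operatorname{dist}\big((x+yj)z,z\big)=2\,\frac{|x|^2+b|y|^2}{|x|^2-b|y|^2}.$$

Rescale $g$ by a rational number so that $g^{-1}\mathcal O\subset\mathcal O_K\oplus\mathcal O_Kj$. Then $h=1/\det g$ is a positive integer. The group $\Gamma$ is the set of elements of determinant one in a finite union of cosets of a lattice in $\mathcal O$. So there are an integer $l\ge1$ and a set $\mathcal C\subset(\mathcal O_K/l\mathcal O_K)^2$ such that
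$$g^{-1}\Gamma=\{x+yj:\ x,y\in\mathcal O_K,\ (x,y)\bmod l\in\mathcal C,\ |x|^2-b|y|^2=h\}.$$
Therefore the number of $\gamma\in\Gamma$ with $2\cosh\operatorname{dist}(\gamma z,gz)\le X$ is
$$\sum_{(x_0,y_0)\in\mathcal C}\ \sum_{0\le n\le h(X-2)/4}\#\{y\equiv y_0:b|y|^2=n\}\cdot\#\{x\equiv x_0:|x|^2=n+h\}.$$
Both factors are coefficients of binary theta series, which are holomorphic forms of weight one on congruence subgroups. By Theorem 1, the count is $c_1X+O(X^{2/3-\delta+\varepsilon})$ for some constant $c_1$. Selberg's asymptotic formula [I, Theorem 12.1] identifies the constant. ∎
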